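\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[textheight=24cm,textwidth=15cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\tN}{\widetilde{\mathcal{N}}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\En}{\mathcal{E}_{1,p}}
\newcommand{\Erel}{\mathcal{E}^{\mathrm{rel}}_{1,p}}
\newcommand{\Mass}{\mathbb{M}}
\newcommand{\Lc}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\tu}{\tilde{u}}
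\newcommand{\eps}{\varepsilon}
\newcommand{\diff}{\,\mathrm{d}}
\newcommand{\st}{\;:\;}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\step}[1]{\medbreak\noindent\emph{#1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\title[Minimal connections and relaxed energy]{Minimal connections and the relaxed energy of Sobolev maps into manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a closed Riemannian manifold $\cN$, a bounded Lipschitz domain $\Omega\subset\R^m$ and an integer $2\le p<m$, we prove that the relaxed energy of a map in $W^{1,p}(\Omega,\cN)$ is the sum of its Sobolev energy and of the infimal mass of the rectifiable chains with coefficients in $\pi_p(\cN)$ that connect its topological singularities. This extends the formula of Bethuel, Brezis and Coron to every dimension and every target, and it characterizes the weak limits of smooth maps. We deduce that the weak density conjecture of Hang and Lin, which is false in general, holds for maps with gradient in $L^p\log L$, and that the weak density of smooth maps between closed manifolds depends only on their homotopy types.
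\end{abstract}

\maketitle

\section{Introduction}

Let $\cN$ be a closed connected Riemannian manifold, isometrically embedded into $\R^\nu$, and let $\Omega\subset\R^m$ be a bounded open set. The Sobolev space $W^{1,p}(\Omega,\cN)$ consists of the maps $u\in W^{1,p}(\Omega,\R^\nu)$ with values in $\cN$ almost everywhere. The \emph{Sobolev energy} and the \emph{relaxed energy} of such a map are
\begin{gather*}
 \En(u,\Omega)=\int_\Omega|Du|^p,\\
 \Erel(u,\Omega)=\inf\Bigl\{\liminf_{n\to\infty}\En(u_n,\Omega)\st u_n\in C^\infty(\bar\Omega,\cN),\ u_n\to u\text{ almost everywhere}\Bigr\}.
\end{gather*}
The same definitions apply when the domain is a closed Riemannian manifold $\cM$. The map $u$ has a \emph{weak-bounded approximation} when its relaxed energy is finite.

\subsection{Weak-bounded approximation}
Smooth maps are strongly dense when $p\ge m$ \cite{SU}. When $p$ is not an integer, weak-bounded and strong approximability are equivalent \cite{Be91}. When $p=1$, every map on a ball has a weak-bounded approximation \cite{Ha94}. We therefore assume throughout that
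\[
 p\text{ is an integer and }2\le p<m .
\]
Hang and Lin \cite[Theorem 7.1]{HL2} proved that if every map in $W^{1,p}(\cM,\cN)$ has a weak-bounded approximation, then $(\cM,\cN)$ has the \emph{$(p-1)$--extension property}: for every continuous map into $\cN$ defined on the $p$--skeleton of a triangulation of $\cM$, the restriction to the $(p-1)$--skeleton extends continuously to $\cM$. They conjectured the converse. It holds for $(p-1)$--connected targets \cite{Ha94}, and for further targets when $p=2$ and $\cM$ is simply connected \cite{PR}. However, Bethuel \cite{Be20} found a map in $W^{1,3}(\B^4,\mathbb S^2)$ with infinite relaxed energy, and Detaille and Van Schaftingen \cite{DVS} gave counterexamples for every $p\ge2$. These counterexamples come from the failure of a linear bound. Indeed, by the uniform boundedness principle of Hang and Lin \cite[Theorem 9.6]{HL3} and of Monteil and Van Schaftingen \cite[Theorem 1.2]{MVS}, if every map in $W^{1,p}(\cM,\cN)$ has a weak-bounded approximation and $\dim\cM=m$, then on the unit ball
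\begin{equation}\label{eqUBP}
 \Erel(u,\B^m)\le C\,\En(u,\B^m)\qquad\text{for every }u\in W^{1,p}(\B^m,\cN).
\end{equation}

This leaves the problem of deciding which maps have a finite relaxed energy, and of computing it. The model is the formula of Bethuel, Brezis and Coron \cite{BBC} (see also \cite{GMS}). In $W^{1,2}(\B^3,\mathbb S^2)$, the relaxed energy exceeds the Sobolev energy by $8\pi$ times the length of a minimal connection of the singularities, in the sense of Brezis, Coron and Lieb \cite{BCL}. Cartesian currents give similar formulas in higher dimensions for targets whose singularities are detected by homology, when $p=2$ \cite{GM} and when $\cN=\mathbb S^p$ \cite{Mu}. Beyond that setting, Hardt and Rivi\`ere \cite{HR03,HR08} connected the Hopf singularities, and more generally the rational homotopy singularities, of weak limits of smooth maps when $m=p+1$.

The closest result to ours is due to Canevari and Orlandi \cite{CO}. They assume that $m=p+1$ and that $\pi_1(\cN)$ acts trivially on $\pi_p(\cN)$. They prove that the relaxed energy is finite exactly when a lower semicontinuous envelope of the flat norm of the singular set is finite. They ask whether the envelope can be dispensed with, whether the gap $\Erel-\En$ can be estimated from both sides, and what happens in higher dimensions or for a nontrivial action.

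\subsection{Minimal connections}
Let $\tN$ be the universal Riemannian covering of $\cN$. An element $\theta$ of $\pi_p(\tN)\simeq\pi_p(\cN)$ is a free homotopy class of maps from $\mathbb S^p$ to $\tN$, and we set
\[
 |\theta|=\inf\Bigl\{\int_{\mathbb S^p}|Df|^p\st f\in\theta\text{ is Lipschitz-continuous}\Bigr\}.
\]
Since $p\ge2$, a map $u\in W^{1,p}(\Omega,\cN)$ has on each convex open subset of $\Omega$ a $W^{1,p}$ lifting into $\tN$, which is unique up to a deck transformation \cite{BC}. These liftings form a section $\tu$ of a bundle over $\Omega$ with fibre $\tN$, whose transition functions are constant deck transformations. A \emph{section} will always be a section of this bundle, and $\simeq$ will denote homotopy through sections. The groups $\pi_p$ of the fibres form a local system $\cG$, on which $|\cdot|$ is well defined. If $\Omega$ is a ball or if $\cN$ is simply connected, then sections are just maps into $\tN$ and $\cG=\pi_p(\tN)$.

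A \emph{chain} is a countable sum $S=\sum_i\theta_i[F_i]$ of finite \emph{mass}
\[
 \Mass(S)=\sum_i|\theta_i|\,\cH^{m-p}(F_i).
\]
Here the $F_i$ are disjoint Borel subsets of cooriented $C^1$ submanifolds of codimension $p$, and each $F_i$ lies in a ball of $\Omega$ over which $\theta_i$ is a constant element of $\cG$. Chains are identified and added as rectifiable currents are. For almost every translate of an oriented $p$--dimensional cube $\tau$, the \emph{intersection number} $S\cdot\tau$ is the finite sum of the multiplicities at the intersection points, each taken with the sign of the intersection.

A \emph{grid} is the image of the standard decomposition of $\R^m$ into unit cubes by $x\mapsto hO(x+a)$, with $h>0$, $O\in SO(m)$ and $a\in[0,1]^m$. The words ``almost every grid'' refer to these parameters. A \emph{cubication} $K$ is a finite union of closed cubes of a grid, and $K^j$ is its $j$--skeleton. Given a continuous section $f$ over $K^p$ and a $p$--cochain $c$ on $K$ with values in $\cG$, we denote by $f\ominus c$ the homotopy class obtained from $f$ by inserting in each $p$--face $\tau$ a sphere of class $-c(\tau)$. A chain $S$ gives the cochain $S_K(\tau)=S\cdot\tau$, and we write $f\ominus S$ for $f\ominus S_K$. For almost every grid, $\tu$ has a homotopy class over $K^p$ \cite{Wh88,BN} (see Section~\ref{secGeneric}), so that $\tu\ominus S$ makes sense.

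\begin{definition}[Connection]
A chain $S$ is a \emph{connection} of $u$ in $\Omega$ whenever, for almost every grid and each of its cubications $K\subset\Omega$, the class $\tu\ominus S$ extends continuously from $K^p$ to $K$. We set
\[
 \Lc(u,\Omega)=\inf\,\{\Mass(S)\st S\text{ is a connection of $u$ in }\Omega\}\in[0,+\infty].
\]
\end{definition}

When $\Omega$ is a ball or when $m=p+1$, this just means that
\begin{equation}\label{eqBall}
 S\cdot\partial\sigma=\deg_u(\sigma)\qquad\text{for almost every $(p+1)$--dimensional cube }\sigma\subset\Omega,
\end{equation}
where $\deg_u(\sigma)$ is the homotopy class of $\tu$ on $\partial\sigma$. In other words, the boundary of $S$ is the topological singular set of $u$. Indeed, \eqref{eqBall} states that $\tu\ominus S$ extends to $K^{p+1}$. Moreover, the union $K$ of all the cubes of a grid contained in a ball is star-shaped, so that $K^p$ is contractible in $K^{p+1}$.

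Our main result computes the relaxed energy with no topological assumption on the domain or on the target.

\begin{theorem}[Formula for the relaxed energy]\label{thmMain}
Let $2\le p<m$ be integers, let $\Omega\subset\R^m$ be a bounded Lipschitz domain and let $\cN$ be a closed connected Riemannian manifold. For every $u\in W^{1,p}(\Omega,\cN)$,
\[
 \Erel(u,\Omega)=\En(u,\Omega)+\Lc(u,\Omega).
\]
In particular, $u$ has a weak-bounded approximation if and only if it has a connection.
\end{theorem}

For $p\ge2$, this answers the questions of \cite{CO} recalled above, with an identity in place of a two-sided estimate. The group $\pi_p(\cN)$ may have torsion, it may be infinitely generated, and it may contain infinitely many classes of bounded energy. When $\cN=\mathbb S^2$ and $p=2$, we have $|\theta|=8\pi|\deg\theta|$ and we recover the formula of \cite{BBC}. When $\cN=\mathbb S^2$ and $p=3$, $|\theta|$ is comparable to the power $3/4$ of the absolute value of the Hopf invariant \cite{Ri}, and the gap is exactly a branched transport cost.

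\subsection{Local and global obstructions}
Let $\cM$ be a closed Riemannian manifold of dimension $m>p$, embedded into a Euclidean space, and let $\Pi_\cM$ be the nearest point retraction defined on a tubular neighbourhood. We call $u\in W^{1,p}(\cM,\cN)$ \emph{topologically admissible} if, for almost every grid and each of its cubications $K$ in that neighbourhood, the restriction of $u\circ\Pi_\cM$ to $K^{p-1}$ extends to a continuous map from $K$ to $\cN$. This is the counterpart for a single map of the condition of Hang and Lin. It turns out to be the only global obstruction.

\begin{theorem}\label{thmGlobal}
A map $u\in W^{1,p}(\cM,\cN)$ has a weak-bounded approximation if and only if it is topologically admissible and $\cM$ is covered by sets $\Phi(\B^m)$, where $\Phi:\bar\B^m\to\cM$ is a smooth embedding such that $\Lc(u\circ\Phi,\B^m)<+\infty$.
\end{theorem}

The local obstruction, in turn, never costs more than a logarithm.

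\begin{theorem}[Logarithmic bound]\label{thmLog}
There exists a constant $C$, depending only on $m$, $p$ and $\cN$, such that for every $u\in W^{1,p}(\B^m,\cN)$,
\[
 \Erel(u,\B^m)\le C\int_{\B^m}|Du|^p\log(2+|Du|).
\]
Consequently, a map $u\in W^{1,p}(\cM,\cN)$ for which $|Du|^p\log(2+|Du|)$ is integrable has a weak-bounded approximation if and only if it is topologically admissible.
\end{theorem}

The logarithm cannot be removed \cite{Be20,DVS}. It matches the lower bound of order $\ell^{p+1}\log\ell$ that the recursion in \cite[\S1.4]{DVS} gives for the relaxed energy of a periodic map on $[0,\ell]^{p+1}$.

Finally, we obtain a converse to the uniform boundedness principle \eqref{eqUBP}.

\begin{cor}\label{corDensity}
Every map in $W^{1,p}(\cM,\cN)$ has a weak-bounded approximation if and only if $(\cM,\cN)$ has the $(p-1)$--extension property and there exists $C$ such that
\begin{equation}\label{eqIso}
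 \Lc(u,\B^m)\le C\,\En(u,\B^m)\qquad\text{for every }u\in W^{1,p}(\B^m,\cN).
\end{equation}
For a given $p$, this property depends only on the homotopy types of $\cM$ and $\cN$.
\end{cor}

We do not obtain an algebraic description of the targets that satisfy \eqref{eqIso}, and we do not claim that the infimum defining $\Lc$ is achieved.

\subsection{Strategy of the proof}
The upper bound in Theorem~\ref{thmMain} combines Bethuel's method of good and bad cubes \cite{Be91}, the removal of singularities of Bethuel and of Hang and Lin \cite{Be91,HL2}, and the dipole construction \cite{BCL,Be90}.

The main difficulty is the lower bound. No Jacobian is available, the singular set is not known beforehand to be a flat chain, and bounded subsets of $\pi_p(\cN)$ need not be finite. We compare $u$ with its smooth approximations $u_n$ through difference cochains $c_n$, and we proceed in two stages.
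\begin{description}
\item[Concentration] On small cubes, $c_n$ behaves like a function of bounded variation of the position of the cube. Since it takes discrete values, it is negligible wherever the limiting energy measure has a small $(m-p)$--dimensional density. The purely unrectifiable part of this measure is invisible to almost every cube. On the rectifiable part, a blow-up argument gives multiplicities with the sharp bound.
\item[Correction] These multiplicities depend on $n$ and need not converge. Instead of passing to a limit, we keep one approximate connection and correct it by a series of chains of small mass.
\end{description}
The first stage is inspired by the slicing proofs of rectifiability of White \cite{Wh99} and of Ambrosio and Kirchheim \cite{AK}, by the scans of Hardt and Rivi\`ere \cite{HR03}, and by Lin's analysis of defect measures \cite{Lin}.

\subsection{Structure of the article}
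Section~\ref{secTools} collects the tools on homotopy classes, grids and chains. The two inequalities of Theorem~\ref{thmMain} are proved in Sections~\ref{secUpper} and~\ref{secLower}. Section~\ref{secAppl} contains the proofs of Theorems~\ref{thmGlobal} and~\ref{thmLog} and of Corollary~\ref{corDensity}.

\section{Toolbox}\label{secTools}

Unless otherwise stated, the constants $C$ depend only on $m$, $p$ and $\cN$. Derivatives of maps defined on polyhedra are tangential. A \emph{box} is a rectangular parallelepiped.

We use the following facts of obstruction theory for bundles with a simply connected fibre \cite[Part III]{St}. The operation $\ominus$ is an action of the group of $p$--cochains on the homotopy classes of sections over $K^p$, and coboundaries act trivially. Two sections that agree on $K^{p-1}$ differ by the action of their difference cochain. The classes of a section on the boundaries of the $(p+1)$--faces form a cocycle, which vanishes exactly when the section extends to $K^{p+1}$, and $\ominus c$ subtracts $\delta c$ from this cocycle. Finally, whether a section extends from a subcomplex depends only on its homotopy class.

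\subsection{Energy of homotopy classes}
Maps from $\mathbb S^p$ to $\cN$ of small energy are homotopic to a constant \cite{SU,BN}. Hence there exists $\eps_0>0$ such that
\begin{equation}\label{eqGap}
 |\theta|\ge\eps_0\qquad\text{whenever }\theta\ne0 .
\end{equation}
The energy is conformally invariant and points have null $p$--capacity in $\R^p$ (see \cite[Lemma 3.2]{MVS}). Therefore, for every $b\in\tN$ and $\eps>0$, the class $\theta$ is represented by a Lipschitz map from $\R^p$ to $\tN$ which equals $b$ outside $\B^p$ and has energy at most $|\theta|+\eps$. It follows that $|\theta+\theta'|\le|\theta|+|\theta'|$.

Let $I=[-1,1]^p$. If $f:I\to\tN$ is Lipschitz and $\int_{\partial I}|Df|^p\le\kappa$, then $f(\partial I)$ has diameter at most $C\kappa^{1/p}$ by Morrey's inequality. When $\kappa$ is small, we extend $f$ to $\R^p$ by contracting its boundary values along geodesics, in the collar $2I\setminus I$, to one of these values. We denote by $\beta(f)\in\pi_p(\tN)$ the class of this extension.

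\begin{lem}\label{lemBeta}
If $\kappa>0$ is small enough, the following assertions hold.
\begin{enumerate}
\item[(i)] $|\beta(f)|\le\int_I|Df|^p+C\int_{\partial I}|Df|^p$.
\item[(ii)] If moreover $\int_I|Df|^p\le\kappa$, then $\beta(f)=0$, and $f$ is homotopic relatively to $\partial I$ to the geodesic cone over $f\vert_{\partial I}$.
\item[(iii)] If $f:I\times[0,1]\to\tN$ is Lipschitz and has energy at most $\kappa$ on each of $\partial I\times\{0\}$, $\partial I\times\{1\}$ and $\partial I\times[0,1]$, then $\beta(f(\cdot,0))=\beta(f(\cdot,1))$.
\end{enumerate}
\end{lem}

\begin{proof}
The collar and the cone have energy at most $C\int_{\partial I}|Df|^p$. This gives (i), and (ii) follows by \eqref{eqGap}. In (iii), the difference of the two classes is, up to a sign, the class of the map on $\partial(I\times[0,1])$ given by $f$ on the lateral side and by the geodesic cones on the two ends. Its energy is at most $C\kappa$, and we conclude by \eqref{eqGap}.
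\end{proof}

\subsection{Restriction to generic skeletons}\label{secGeneric}
We recall a construction of the homotopy class of a Sobolev map that reduces every topological statement to one on Lipschitz maps. The selection of generic sets by a summable function is in the spirit of \cite{BPVS}.

Let $A\subset\R^m$ be bounded and open and let $u\in W^{1,p}(A,\cN)$. Let $g\in L^p(\R^m)$ be a large multiple of the maximal function of $|Du|\mathbf 1_A$, redefined to be $+\infty$ on a suitable null set. We have the classical pointwise inequalities (see \cite{Ha96})
\begin{equation}\label{eqPointwise}
 d_{\tN}(\tu(x),\tu(y))\le|x-y|\,(g(x)+g(y)),\qquad \frac1{|B_r|}\int_{B_r(x)}|u-u(x)|\le r\,g(x),
\end{equation}
whenever $x$ and $y$ lie in a ball contained in $A$ and $B_r(x)\subset A$, respectively.

We work in a fixed relatively compact open subset of $A$, in which we set $E_\lambda=\{g\le\lambda\}$. For large $\lambda$, the map $u$ is $2\lambda$--Lipschitz on $E_\lambda$, and thus has a $2\lambda$--Lipschitz extension with values in $\R^\nu$. At a point within distance $1/(C\lambda)$ of some $y\in E_\lambda$, we project this extension on $\cN$ and take the preimage in $\tN$ close to $\tu(y)$. By \eqref{eqPointwise} the result does not depend on $y$. We obtain a locally $C\lambda$--Lipschitz section $\tu_\lambda$ on this neighbourhood of $E_\lambda$, equal to $\tu$ on $E_\lambda$.

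A box of dimension at most $p$ is \emph{regular} if $g^p$ is integrable on it and on all its faces. Almost every translate of a box is regular. On a regular box $\tau$ of dimension $j$ we have $\cH^j(\tau\setminus E_\lambda)=o(\lambda^{-p})$, so every point of $\tau$ is within distance $o(1/\lambda)$ of $E_\lambda$. Hence $\tu_\lambda$ is defined on $\tau$ for large $\lambda$, and
\[
 |D(\tu_\lambda\vert_\tau)|\le Cg\quad\text{almost everywhere on }\tau,\qquad
 \lim_{\lambda\to\infty}\ \sup_{\lambda\le\lambda'\le2\lambda}\ \sup_\tau d_{\tN}(\tu_\lambda,\tu_{\lambda'})=0 .
\]
On a finite union of regular boxes, the homotopy class of $\tu_\lambda$ is therefore independent of $\lambda$ when $\lambda$ is large. This is the \emph{homotopy class of $\tu$}. On regular boxes of dimension less than $p$, Morrey's inequality shows that $\tu_\lambda$ converges uniformly to the continuous representative of $\tu$.

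In particular $\deg_u(\sigma)$ is defined for every $(p+1)$--dimensional box $\sigma$ whose boundary faces are regular. It is additive under subdivisions and it defines a cocycle on almost every grid. If $\sigma$ has diameter $h$, then
\begin{equation}\label{eqDegree}
 |\deg_u(\sigma)|\le C\int_{\partial\sigma}g^p\,\mathbf 1_{\{g>1/(Ch)\}},
\end{equation}
where $C$ also depends on a bound for the ratios of the sides of $\sigma$. Indeed $|\deg_u(\sigma)|\le C\int_{\partial\sigma}g^p$, and when the left-hand side is not zero the contribution of the small values of $g$ is absorbed by \eqref{eqGap}.

\subsection{Chains and grids}
When $h$ and $O$ are fixed, $\PP$ and $\EE$ refer to the uniform distribution of $a\in[0,1]^m$. For a $p$--cochain $c$ on a cubication $K$ of mesh $h$, we set
\[
 \|c\|=h^{m-p}\sum_\tau|c(\tau)| .
\]
By the area formula, for every chain $S$ and every $p$--dimensional box $\tau$,
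\begin{equation}\label{eqArea}
 \int|S\cdot(x+\tau)|\diff x\le\cH^p(\tau)\,\Mass(S),\qquad\text{and thus}\qquad\EE\|S_K\|\le C\,\Mass(S).
\end{equation}
The \emph{dual face} $\tau^*$ of a $p$--face $\tau$ is the $(m-p)$--dimensional cube of side $h$, with edges parallel to the grid, that has the same centre as $\tau$ and is orthogonal to it. It is cooriented by $\tau$. The \emph{dual chain} $c^*$ is the restriction of $\sum_\tau c(\tau)[\tau^*]$ to the interior of $K$; it satisfies $\Mass(c^*)\le\|c\|$.

A \emph{boundary} is a finite sum $Z$ of chains $\theta\,\partial Y$, where $Y$ is an $(m-p+1)$--dimensional integral current compactly supported in a ball of the domain. For almost every grid, $\partial Y\cdot\tau=\pm Y\cdot\partial\tau$, with a sign depending only on the dimensions \cite[4.3]{Fe}. Hence $Z_K$ is a coboundary and
\begin{equation}\label{eqBoundary}
 f\ominus Z\simeq f\qquad\text{for every section $f$ over }K^p .
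\end{equation}

The next lemma is a variant of the deformation theorem (compare with \cite{WhDef}).

\begin{lem}[Deformation]\label{lemDeform}
Let $F$ be a compact subset of a cooriented $C^1$ submanifold of codimension $p$, contained in an open ball $B$, let $O\in SO(m)$ and let $\eta>0$. If $h$ is small enough, then with probability at least $1-\eta$,
\[
 \sum_\tau([F]\cdot\tau)[\tau^*]=[F]+W+\partial Y,\qquad\Mass(W)\le\eta,
\]
where the sum runs over the $p$--faces of the grid, $W$ is an integer rectifiable current, $Y$ is an integral current, both compactly supported in $B$, and $\Mass$ is the usual mass.
\end{lem}

\begin{proof}
By \eqref{eqArea} and Markov's inequality, we can replace $F$ by a set that differs from it by a set of small $\cH^{m-p}$ measure. We thus assume that $F$ is a finite union of disjoint closed $C^1$ discs. Let $T_h$ denote the left-hand side. The coefficients of $\partial T_h$ are, up to signs, the intersection numbers of $\partial[F]$ with the $(p+1)$--faces. By the area formula, $\EE(\Mass(T_h)+\Mass(\partial T_h))$ is bounded.

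In the coordinates of the grid, consider a smooth form $\omega=\varphi\diff x_J$ of degree $m-p$. Let $\psi(z)$ be the signed sum of $\varphi$ over $\{x\in F\st x_J=z\}$. The function $\psi$ is integrable and its integral is $[F](\omega)$. Up to an error of mean $O(h)$, the number $T_h(\omega)$ is a randomly shifted Riemann sum of $\psi$. It therefore converges in mean to $[F](\omega)$.

Integral currents supported in a closed ball, with a given bound on the mass and on the mass of the boundary, form a compact set for the integral flat distance \cite[4.2.17]{Fe}. On this set the flat and weak topologies agree. Hence $T_h\to[F]$ in probability for the flat distance, which is the conclusion.
\end{proof}

\subsection{Retraction on the skeleton}
We identify each cube of a cubication $K$ of mesh $h$ with $[-1,1]^m$. We let $\varrho(x)$ be the $(p+1)$--th smallest of $|x_1|,\dots,|x_m|$. The set $K^\perp=\{\varrho=0\}$ is the dual skeleton of dimension $m-p-1$. In each cube, $\{\varrho<s\}$ has measure at most $Cs^{p+1}h^m$, so that $\varrho^{-p}$ is integrable.

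For $t\in(0,1]$, let $\Psi_t(x)$ be the point with coordinates $\max\{-1,\min\{1,x_i/t\}\}$. These definitions agree on common faces, and $\Psi_1$ is the identity. The map $\rho(x)=\Psi_{\varrho(x)}(x)$ is a deformation retraction of $K\setminus K^\perp$ on $K^p$, with $|D\rho|\le C/\varrho$. For every cube $Q$ and every Lipschitz map $f$ on $Q^p$,
\begin{equation}\label{eqHomogeneous}
 \int_Q|D(f\circ\rho)|^p\le Ch^{m-p}\int_{Q^p}|Df|^p .
\end{equation}
Indeed, where the $p$ smallest coordinates are $x'=(x_1,\dots,x_p)$, the function $\varrho$ depends only on the other coordinates and $\rho(x)=(x'/\varrho,\pm1,\dots,\pm1)$; it suffices to integrate first in $x'$. Sections are composed with $\rho$ by trivializing the bundle over each cube.

\begin{lem}[Change of grid]\label{lemTransfer}
Let $f$ and $f'$ be continuous sections over $K\setminus K^\perp$ and assume that $f\ominus c\simeq f'$ on $K^p$. Then, for almost every grid and each of its cubications $K_1$ contained in the interior of $K$, we have $f\ominus c^*\simeq f'$ on $K_1^p$.
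\end{lem}

\begin{proof}
The preimage by $\rho$ of the centre of a $p$--face $\tau$ is $\tau^*\cap K\setminus K^\perp$. For almost every grid, $K_1^p$ avoids $K^\perp$ and meets the dual faces at finitely many points. Near each of these, $\rho$ is a homeomorphism from $K_1^p$ onto a neighbourhood of the centre of $\tau$, with degree equal to the sign of the intersection. We represent $f\ominus c$ by a section $f''$ that differs from $f$ only in very small discs around the centres. On $K_1^p$ we then have
\[
 f\ominus c^*\simeq(f\circ\rho)\ominus c^*\simeq f''\circ\rho\simeq f'\circ\rho\simeq f' .\qedhere
\]
\end{proof}

\section{Upper bound on the relaxed energy}\label{secUpper}

By a diagonal argument, the relaxed energy is lower semicontinuous for the convergence in measure. Lipschitz maps defined near the closure of the domain can be used in its definition, since they are strong limits of smooth maps.

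\subsection{Approximation from a cochain}
The first lemma is essentially known \cite{Be91,HL2}; we include a proof.

\begin{lem}[Removing inessential singularities]\label{lemRemove}
Let $v:K\setminus K^\perp\to\cN$ be locally Lipschitz, with $|Dv|\dist(\cdot,K^\perp)$ bounded. If $v\vert_{K^p}$ extends continuously to $K$, then $v$ is a strong limit in $W^{1,p}$ of Lipschitz maps from $K$ to $\cN$.
\end{lem}

\begin{proof}
In this proof the constants depend on $v$ and $K$. We subdivide each edge of $K$ into an odd number of equal parts, and get a cubication $K_\ell$ of small mesh $\ell$. We use the functions $\varrho$ and $\Psi_t$ of $K_\ell$. Let $U$ be the union of the cubes of $K_\ell$ that meet $K^\perp$, and let $X$ be the union of the other cubes and of $K_\ell^p$. The set $X$ is at distance at least $\ell/2$ from $K^\perp$, so that $|Dv|\le C/\ell$ on $X$. Since $K\setminus K^\perp$ retracts by deformation on $K^p$, the map $v\vert_X$ is homotopic to the restriction of a continuous map on $K$. It thus has a Lipschitz extension $f:K\to\cN$.

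Let $\chi=\min\{1,\dist_\infty(\cdot,U)/\ell\}$. For $s\in(0,1)$ we set
\[
 v_s(x)=f\bigl(\Psi_{t(x)}(x)\bigr),\qquad t=\max\{\varrho,\chi,s\}.
\]
This map is Lipschitz. It equals $v$ except on the $O(\ell^{p+1-m})$ cubes that touch $U$. Outside $U\cap\{\varrho<s\}$, the point $\Psi_{t(x)}(x)$ belongs to $X$, so that $|Dv_s|\le C/(\ell\varrho)$. The set $U\cap\{\varrho<s\}$ has measure at most $Cs^{p+1}$, and there $|Dv_s|\le C\Lip(f)/s$. The energy of $v_s$ on the cubes touching $U$ is therefore at most $C\ell+C\Lip(f)^ps$. We choose first $\ell$ and then $s$ small.
\end{proof}

In the next two statements, $u\in W^{1,p}(A,\cN)$, the set $A'\Subset A$ is open, $O\in SO(m)$ is fixed, and $K$ is the union of the cubes of the grid that meet $\overline{A'}$.

\begin{prop}\label{propGrid}
There exist random variables $\omega_h\ge0$, with $\EE\,\omega_h\to0$ as $h\to0$, with the following property. For small $h$, almost every $a$ and every $p$--cochain $c$ on $K$, there exists a locally Lipschitz section $\tilde v$ over $K\setminus K^\perp$ such that $|D\tilde v|\dist(\cdot,K^\perp)$ is bounded, $\tilde v\simeq\tu\ominus c$ on $K^p$, and its projection $v$ on $\cN$ satisfies
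\[
 \En(v,A')\le\En(u,A')+C\|c\|+\omega_h,\qquad\int_{A'}|v-u|^p\le Ch^p\|c\|+\omega_h .
\]
\end{prop}

\begin{proof}
\emph{Step 1: Good and bad cubes.}
For a cube $Q$ of $K$, let
\[
 e(Q)=\sum_{j=0}^ph^{p-j}\int_{Q^j}g^p .
\]
We fix a small constant $\kappa_1>0$. The cube $Q$ is \emph{good} if $e(Q)\le\kappa_1$ and $c$ vanishes on its faces, and it is \emph{bad} otherwise. Let $\omega'_h=h^{m-p}\sum_{e(Q)>\kappa_1}e(Q)$. When $e(Q)>\kappa_1$, at least half of $e(Q)$ comes from the set $\{g>1/(Ch)\}$. Hence
\[
 \EE\,\omega_h'\le C\int_{\{g>1/(Ch)\}}g^p\longrightarrow0 .
\]
There are at most $Ch^{p-m}(\omega_h'+\|c\|)$ bad cubes.

\step{Step 2: Construction on the skeleton.}
We start from $\tu_\lambda$ on $K^p$, with $\lambda$ large. On each $p$--face of a good cube we replace it by the geodesic cone over its boundary values; by Lemma~\ref{lemBeta} this does not change the homotopy class. On each face $\tau$ with $c(\tau)\ne0$, we make it constant on a very small disc and insert there an almost minimizing representative of $-c(\tau)$. We obtain a Lipschitz section $\tilde f$ in the class $\tu\ominus c$, whose projection $f$ satisfies, for every cube $Q$,
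\begin{equation}\label{eqSkeleton}
 \int_{Q^p}|Df|^p\le C\Bigl(e(Q)+\sum_{\tau\subset Q}|c(\tau)|\Bigr).
\end{equation}
If $Q$ is good and $z$ is one of its vertices, then $|f-u(z)|\le C\kappa_1^{1/p}$ on $Q^p$ by Morrey's inequality.

\step{Step 3: Gluing.}
Let $u^h$ be the mollification of $u$ at scale $h$. By \eqref{eqPointwise}, on a good cube we have $|u^h-u(z)|+h|Du^h|\le C\kappa_1^{1/p}$. Let $\Pi_\cN:\R^\nu\to\R^\nu$ be smooth, compactly supported and equal to the nearest point retraction near $\cN$. Let $\chi=\min\{1,\dist_\infty(\cdot,\text{bad cubes})/h\}$, and set
\[
 v=\Pi_\cN\bigl(\chi\,u^h+(1-\chi)\,f\circ\rho\bigr).
\]
If $\kappa_1$ is small, $v$ takes its values in $\cN$ and is uniformly close to $f\circ\rho$. It is thus the projection of a section $\tilde v\simeq\tilde f\circ\rho$.

On the cubes that touch no bad cube, $v=\Pi_\cN\circ u^h$, and $\Pi_\cN\circ u^h\to u$ in $W^{1,p}(A')$. The other cubes have total measure at most $Ch^p(\omega_h'+\|c\|)$. By \eqref{eqHomogeneous} and \eqref{eqSkeleton}, they carry an energy at most $C(\omega_h'+\|c\|)$. The conclusion follows.
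\end{proof}

\begin{cor}\label{corRough}
Let $\Lambda\ge0$. Assume that along a sequence $h\to0$, with probability at least $1/2$, there exists a cochain $c$ such that $\|c\|\le\Lambda$ and $\tu\ominus c$ extends to $K$. Then
\[
 \Erel(u,A')\le\En(u,A')+C\Lambda .
\]
In particular, if $S$ is a connection of $u$ in $A$, then $\Erel(u,A')\le\En(u,A')+C\,\Mass(S)$.
\end{cor}

\begin{proof}
The first assertion follows from Proposition~\ref{propGrid} and Lemma~\ref{lemRemove}. For the second one, we choose by Fubini's theorem a rotation $O$ and a sequence $h\to0$ such that $\tu\ominus S$ extends to $K$ for almost every $a$, and we use \eqref{eqArea}.
\end{proof}

\subsection{Inserting dipoles}
We now replace the constant $C$ by $1$, first for maps that are Lipschitz away from a polyhedron.

\begin{lem}\label{lemDipole}
Let $v\in W^{1,p}(A,\cN)$ be locally Lipschitz outside a finite union $L$ of closed boxes of dimension $m-p-1$, and let $S$ be a connection of $v$ in $A$. For every open set $A'\Subset A$,
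\[
 \Erel(v,A')\le\En(v,A)+\Mass(S).
\]
\end{lem}

\begin{proof}
Let $\eps\in(0,1/4)$. At almost every point for the mass measure of $S$, the chain $S$ agrees on the ball of radius $r$ with a nonzero constant multiple of a $C^1$ submanifold, up to a mass $o(r^{m-p})$. By the Vitali--Besicovitch covering theorem, there exist finitely many disjoint closed balls $B_i\subset A\setminus L$ of radii $r_i\le\eps$, classes $\theta_i\ne0$ and discs $D_i\subset B_i$ such that
\[
 \Mass\Bigl(S-\sum_i\theta_i[D_i]\Bigr)\le C\eps\,\Mass(S),\qquad\bigl(r_i\Lip(v\vert_{B_i})\bigr)^p\le\eps^{p+1}.
\]
In suitable orthonormal coordinates $(y,z)\in\R^{m-p}\times\R^p$ centred at the centre of $B_i$, the disc $D_i$ is a graph $\{z=\gamma_i(y),\ |y|\le s_i\}$, with $s_i=(1-2\eps)r_i$, $\gamma_i(0)=0$ and $|D\gamma_i|\le\eps$. By \eqref{eqGap}, $\sum_ir_i^{m-p}\le C\,\Mass(S)$.

We open the map in each ball, in the spirit of \cite{BL}. We compose $\tilde v$ with a $C/\eps$--Lipschitz radial map of $B_i$ that fixes $\partial B_i$ and sends the concentric ball of radius $(1-\eps)r_i$ to the centre. This costs an energy at most $C\eps\,r_i^{m-p}$, and the section now takes a constant value $b_i$ on the smaller ball.

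Let $f_i:\R^p\to\tN$ represent $-\theta_i$, with $f_i=b_i$ outside $\B^p$ and with energy at most $(1+\eps)|\theta_i|$. We replace the constant $b_i$ by
\[
 f_i\Bigl(\frac{z-\gamma_i(y)}{\eps\,(s_i-|y|)}\Bigr)\qquad\text{on the set }\{|z-\gamma_i(y)|<\eps\,(s_i-|y|)\},
\]
which is contained in the smaller ball. Integrating first in $z$, we see that this adds an energy at most $(1+C\eps)|\theta_i|\cH^{m-p}(D_i)$. The resulting section $\tilde w$ is locally Lipschitz outside $L\cup\bigcup_i\partial D_i$. Its projection $w\in W^{1,p}(A,\cN)$ satisfies
\[
 \En(w,A)\le\En(v,A)+(1+C\eps)\Mass(S).
\]

For almost every grid, the $p$--skeleton avoids $L$ and the sets $\partial D_i$, and it is transversal to the discs $D_i$. Making the tubes thinner is then a homotopy on the skeleton, which shows that $\tilde w\simeq\tilde v\ominus\sum_i\theta_i[D_i]$. Hence $S-\sum_i\theta_i[D_i]$ is a connection of $w$. By Corollary~\ref{corRough},
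\[
 \Erel(w,A')\le\En(v,A)+(1+C\eps)\Mass(S).
\]
Since $w=v$ outside a set of measure at most $C\eps^p\Mass(S)$, we conclude by letting $\eps\to0$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thmMain}]
Let $S$ be a connection of $u$ in $\Omega$, let $A'\Subset A\Subset\Omega$ be open and let $\eps>0$. We write $S=\sum_{i=1}^k\theta_i[F_i]+S'$, with $F_i$ compact, $\sum_i|\theta_i|\cH^{m-p}(F_i)\le\Mass(S)$ and $\Mass(S')\le\eps$.

Let $K$ be the union of the cubes that meet $\bar A$, and let $v$ be given by Proposition~\ref{propGrid} with $c=0$. By \eqref{eqArea} and Lemma~\ref{lemDeform}, we can choose a grid of small mesh such that $\tu\ominus S$ extends to $K$, $\omega_h\le\eps$, and
\[
 (S_K)^*=\sum_{i=1}^k\theta_i[F_i]+W+Z\quad\text{in }A,
\]
where $\Mass(W)\le C\eps$ and $Z$ is a boundary. Since $\tilde v\simeq\tu$ on $K^p$, Lemma~\ref{lemTransfer} shows that $(S_K)^*$ is a connection of $v$ in $A$. By \eqref{eqBoundary}, so is $\sum_i\theta_i[F_i]+W$. Lemma~\ref{lemDipole} gives
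\[
 \Erel(v,A')\le\En(u,\Omega)+\Mass(S)+C\eps .
\]
Letting $\eps\to0$, we get $\Erel(u,A')\le\En(u,\Omega)+\Mass(S)$ for every $A'\Subset\Omega$.

Since $\Omega$ is Lipschitz, the flow of a smooth vector field transversal to $\partial\Omega$ gives diffeomorphisms $\Phi_j$ that converge to the identity in $C^1$ and satisfy $\Phi_j(\bar\Omega)\subset\Omega$. Then
\[
 \Erel(u,\Omega)\le\liminf_{j\to\infty}\Erel(u\circ\Phi_j,\Omega)\le\liminf_{j\to\infty}\Erel(u,\Phi_j(\Omega))\le\En(u,\Omega)+\Mass(S).\qedhere
\]
\end{proof}

\section{Lower bound on the relaxed energy}\label{secLower}

We assume in this section that $\Erel(u,\Omega)<+\infty$. We take smooth maps $u_n$ converging almost everywhere to $u$, with $\En(u_n,\Omega)\to\Erel(u,\Omega)$. By a bi-Lipschitz reflection across $\partial\Omega$, we extend all these maps to a bounded open set $A\supset\bar\Omega$. The maps $u_n$ are then locally Lipschitz and have bounded energies on $A$.

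On a ball, suitably normalized liftings of $u_n$ converge, up to a subsequence, to any prescribed lifting of $u$, by the Poincar\'e inequality and Rellich's theorem. On the intersection of two balls, the deck transformations relating these liftings converge, and are thus eventually constant. After shrinking $A$ and passing to a subsequence, each $u_n$ is therefore the projection of a section $\tu_n$ of the bundle of $u$, and $\tu_n\to\tu$ almost everywhere.

We set $e_n=|Du_n|^p+g^p$. We can assume that the measures $\mu_n=e_n\diff x$ converge weakly-$*$ on $A$ to a finite measure $\mu$. We fix an open set $A'$ with $\bar\Omega\subset A'\Subset A$, and we let $M=\sup_n\mu_n(A)$.

\subsection{Difference cochains}
We fix $\iota>0$, small compared to the convexity radius of $\tN$. Let $\tau$ be an oriented regular $p$--dimensional box such that
\begin{equation}\label{eqClose}
 \sup_{\partial\tau}d_{\tN}(\tu,\tu_n)<\iota .
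\end{equation}
We glue $\tu_\lambda\vert_\tau$ to $\tu_n\vert_\tau$, taken with the opposite orientation, by shortest geodesics over $\partial\tau$. For large $\lambda$ the class of the resulting sphere does not depend on $\lambda$, and we denote it by $c_n(\tau)$. If \eqref{eqClose} fails, we set $c_n(\tau)=0$.

Whenever \eqref{eqClose} holds for all the boxes involved, $c_n$ is additive under subdivisions and, since $\tu_n$ is continuous,
\begin{equation}\label{eqDifference}
 \tu\ominus c_n\simeq\tu_n\quad\text{on }K^p,\qquad c_n(\partial\sigma)=\deg_u(\sigma).
\end{equation}

\begin{lem}\label{lemDifference}
Let $\tau$ be a $p$--dimensional box, and consider its translates $x+\tau$ contained in a given compact subset of $A$. Outside a set of points $x$ whose measure tends to $0$ as $n\to\infty$, the box $x+\tau$ satisfies \eqref{eqClose} and, if the ratios of the sides of $\tau$ are at most $2$,
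\[
 |c_n(x+\tau)|\le C\int_{x+\tau}e_n .
\]
\end{lem}

\begin{proof}
As functions of $x$, the integrals $\int_{x+\partial\tau}e_n$ are bounded in $L^1$, and the integrals $\int_{x+\partial\tau}\min\{1,d_{\tN}(\tu,\tu_n)\}$ tend to $0$ in $L^1$. Since $\dim\partial\tau<p$, Morrey's inequality implies that $\sup_{x+\partial\tau}d_{\tN}(\tu,\tu_n)\to0$ in measure.

For small $t$, the boundary of $\tau\times[0,t]$ with its length metric is bi-Lipschitz equivalent to a round sphere, with a uniform constant. We place the geodesics on $\partial\tau\times[0,t]$ and obtain
\[
 |c_n(x+\tau)|\le C\int_{x+\tau}e_n+Ct\int_{x+\partial\tau}e_n+Ct^{1-p}\int_{x+\partial\tau}d_{\tN}(\tu,\tu_n)^p .
\]
If $t$ is small and then $n$ is large, the last two terms add up to at most $\eps_0/2$ outside a set of small measure. They are then absorbed by \eqref{eqGap}.
\end{proof}

In what follows, a \emph{unit cube} is an oriented cube $\tau=O([0,1]^p\times\{0\})$ with $O\in SO(m)$. For $\Lambda\ge1$ we use the truncated norm $|\theta|_\Lambda=\min\{|\theta|,\Lambda\}$, which is still subadditive. With this norm, the exceptional sets of Lemma~\ref{lemDifference} do not contribute to integrals as $n\to\infty$.

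\subsection{Points of low density}
The estimate of Lemma~\ref{lemDifference} improves by an arbitrarily small factor where $\mu$ has a small density.

\begin{lem}\label{lemLow}
For every $\eta\in(0,1/4)$ there exists $\gamma>0$ such that, with
\[
 X_h=\bigl\{x\in A'\st\mu(\bar B_{2\sqrt m\,h}(x))<\gamma h^{m-p}\bigr\},
\]
we have, for every unit cube $\tau$ and every $\Lambda\ge1$,
\[
 \limsup_{h\to0}\ \limsup_{n\to\infty}\ h^{-p}\int_{X_h}|c_n(x+h\tau)|_\Lambda\diff x\le C\eta M .
\]
\end{lem}

\begin{proof}
We use coordinates in which $\tau=[0,1]^p\times\{0\}$, and we set $f_n(x)=c_n(x+h\tau)$. Let $\xi$ be a coordinate vector and let $t\in[\eta h,2\eta h]$. Outside a set of vanishing measure, additivity and \eqref{eqDifference} express $f_n(x+t\xi)-f_n(x)$ as a signed sum of the following terms:
\begin{itemize}
\item the values of $c_n$ on at most $2p$ boxes, each swept by a $(p-1)$--face of $x+h\tau$ along the segment $[0,t\xi]$;
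\item when $\xi$ is orthogonal to $\tau$, the degree of $u$ on the box swept by $x+h\tau$.
\end{itemize}
We cut the boxes of the first kind into boxes with side ratios at most $2$ and apply Lemma~\ref{lemDifference}. We estimate the degree by \eqref{eqDegree}, with a constant $C_\eta$ depending on $\eta$. Combining $m$ such translations, we get for every $b\in P_h=[\eta h,2\eta h]^m$,
\begin{equation}\label{eqBV}
 \limsup_{n\to\infty}h^{-p}\int_{A'}|f_n(x+b)-f_n(x)|_\Lambda\diff x\le C\eta M+C_\eta\int_{\{g>1/(C_\eta h)\}}g^p .
\end{equation}
The last term tends to $0$ with $h$.

On the other hand, if $x\in X_h$, then by Lemma~\ref{lemDifference} and \eqref{eqGap},
\[
 \limsup_{n\to\infty}\bigl|\{b\in P_h\st f_n(x+b)\ne0\}\bigr|\le Ch^p\mu(\bar B_{2\sqrt m\,h}(x))\le C\gamma h^m\le\tfrac14|P_h|,
\]
provided that $\gamma$ is a small multiple of $\eta^m$. For each $x\in X_h$ we thus have, when $n$ is large,
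\[
 |f_n(x)|_\Lambda\le\frac2{|P_h|}\int_{P_h}|f_n(x+b)-f_n(x)|_\Lambda\diff b .
\]
We integrate over $X_h$ and use \eqref{eqBV}. Fatou's lemma for upper limits applies, since all the integrands are bounded by $\Lambda$.
\end{proof}

\subsection{Multiplicities on the rectifiable part}
Let $\Gamma$ be a cooriented $C^1$ submanifold of codimension $p$ contained in a ball of $A$. We call $y\in\Gamma$ a \emph{flat point} of $\Gamma$ if it is a Lebesgue point of $\mu\res\Gamma$ with respect to $\cH^{m-p}\res\Gamma$, with a finite density $\Theta(y)$, and if
\begin{equation}\label{eqFlat}
 \lim_{r\to0}r^{p-m}\mu(\bar B_r(y)\setminus\Gamma)=0 .
\end{equation}
By the density theorems \cite[2.9, 2.10.19]{Fe}, $\cH^{m-p}$--almost every point of $\Gamma$ is flat, and $\mu=\Theta\,\cH^{m-p}$ on the set of flat points.

\begin{lem}\label{lemMult}
Let $F_0$ be a compact set of flat points of $\Gamma$ on which \eqref{eqFlat} holds uniformly. For every nonempty compact set $F\subset F_0$ of small enough diameter, there exists a sequence $(\theta_n)$ in $\pi_p(\tN)$ such that
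\begin{equation}\label{eqSharp}
 \limsup_{n\to\infty}|\theta_n|\le\Theta(y)\qquad\text{for every }y\in F
\end{equation}
and such that, for every unit cube $\tau$ and every $r>0$,
\begin{equation}\label{eqBlowup}
 \lim_{h\to0}\ \sup_{y\in F}\ \limsup_{n\to\infty}\ h^{-m}\bigl|\{x\in B_{rh}(y)\st c_n(x+h\tau)\ne\theta_n[\Gamma]\cdot(x+h\tau)\}\bigr|=0 .
\end{equation}
\end{lem}

\begin{proof}
For an affine map $\phi:I\to\R^m$, we set $b_n(y,h,\phi)=-\beta(\tu_n\circ(y+h\phi))$ when this class is defined. Consider a statement depending on $y$, $h$, $n$ and on random translations. We say that it holds \emph{typically near $y_0$} if there is a neighbourhood $V$ of $y_0$ such that the probability of its failure satisfies
\[
 \lim_{h\to0}\ \sup_{y\in V}\ \limsup_{n\to\infty}\ \PP(\text{failure})=0 .
\]
Here $y$ ranges over $F_0$, and over $F$ once this set has been fixed. A statement involving an undefined class is considered to fail.

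\step{Step 1: Moving a cube.}
Let $y_0\in F_0$. Assume that the sets $((1-t)\phi_0+t\phi_1)(\partial I)$, $t\in[0,1]$, are at distance more than $\eta$ from the tangent space $T_{y_0}\Gamma$. Let $a_0,a_1$ be independent and uniformly distributed in $B_\eta$. We claim that typically near $y_0$,
\begin{equation}\label{eqMove}
 b_n(y,h,\phi_0+a_0)=b_n(y,h,\phi_1+a_1).
\end{equation}
Consider the homotopy
\[
 f(z,t)=\tu_n\bigl(y+h\,[(1-t)(\phi_0(z)+a_0)+t(\phi_1(z)+a_1)]\bigr).
\]
For $y$ close to $y_0$, small $h$ and $z\in\partial I$, the argument of $\tu_n$ stays in a compact subset of $\bar B_{Ch}(y)\setminus\Gamma$. Its law has density at most $Ch^{-m}$; here $C$ depends on $\eta$ and on bounds for $\phi_0$ and $\phi_1$. As $n\to\infty$, the expectations of the three energies in Lemma~\ref{lemBeta} (iii) thus have upper limits at most $Ch^{p-m}\mu(\bar B_{Ch}(y)\setminus\Gamma)$. The claim follows from \eqref{eqFlat} and Markov's inequality.

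\step{Step 2: Definition of the multiplicities.}
Let $\phi_*$ be the restriction to $I$ of a positively oriented linear isometry onto the normal space at $y_0$. We apply Step 1 to $\phi_*$ and $s\phi_*$ with $\eta=1/2$; the estimate is uniform in $s\in[3/4,1]$. Restricting $a_0$ and $a_1$ to balls of comparable radii only multiplies the probability of failure by a constant. Hence there exist $h_0>0$ and a neighbourhood $V$ of $y_0$ in $F_0$ such that, for $a,a'$ independent and uniform in $B_{1/4}$,
\[
 \limsup_{n\to\infty}\PP\bigl(b_n(y,h,\phi_*+a)=b_n(y',h',\phi_*+a')\text{ fails}\bigr)<\tfrac1{10}
\]
whenever $y,y'\in V$, $|y-y'|\le h/8$ and $3h/4\le h'\le h\le h_0$.

Taking $(y',h')=(y,h)$, we see that for large $n$ the class $b_n(y,h,\phi_*+a)$ takes some value $\theta_n(y,h)$ with probability more than $9/10$. The general case then shows that $\theta_n(y,h)=\theta_n(y',h')$ for large $n$.

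Assume that $F\subset V$ and that $F$ has diameter at most $h_0/8$. By compactness of $F_0$, every subset of small enough diameter is of this kind for some $y_0$. Any two elements of $F\times(0,h_0]$ are related by finitely many of the above comparisons. There is thus a single sequence $(\theta_n)$ such that, for each $(y,h)$, we have $\theta_n(y,h)=\theta_n$ for large $n$. By Step 1, $b_n(y,h,\phi_*+a)=\theta_n$ typically near each point of $F$.

\step{Step 3: Arbitrary cubes.}
Let $y_1\in F$. Let $\mathcal A^+$ and $\mathcal A^-$ be the sets of affine maps $\phi$ that meet $T_{y_1}\Gamma$ transversally at an interior point of $I$, with positive and negative sign respectively. Let $\mathcal A^0$ be the set of those with $\phi(I)\cap T_{y_1}\Gamma=\emptyset$. The set $\mathcal A^+$ is open, and it is connected because $GL_p^+(\R)$ is. It contains $\phi_*$ if $V$ was chosen small.

We join any $\phi\in\mathcal A^+$ to $\phi_*$ by a polygonal path in $\mathcal A^+$ and apply \eqref{eqMove} on each segment. This gives $b_n(y,h,\phi+a)=\theta_n$ typically near $y_1$, when $a$ is uniform in a small enough ball. By a reflection of $I$, the value is $-\theta_n$ for $\phi\in\mathcal A^-$. For $\phi\in\mathcal A^0$ the value is $0$, by Lemma~\ref{lemBeta} (ii) and \eqref{eqFlat}. In the three cases, when $h$ is small and $y$ is close to $y_1$, this value is the intersection number of $\theta_n[\Gamma]$ with $y+h(\phi+a)$.

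Now let $\phi$ parametrize $\tau$. We have $\int_{B_{Ch}(y)}g^p\le\mu(\bar B_{Ch}(y)\setminus\Gamma)$. Hence, by Lemma~\ref{lemBeta} (ii), typically $\beta(\tu_\lambda)=0$ on the cubes under consideration. By Lemma~\ref{lemDifference}, typically $c_n=\beta(\tu_\lambda)-\beta(\tu_n)=b_n$ on them. The points $x$ such that $\phi+x\in\mathcal A^+\cup\mathcal A^-\cup\mathcal A^0$ form an open set of full measure. We can thus cover $B_r$, up to a set of arbitrarily small measure, by finitely many of the small balls above. Then \eqref{eqBlowup} follows from the compactness of $F$.

\step{Step 4: The sharp bound.}
Fix $y\in F$, and let $\phi$ be the restriction to $I$ of a positively oriented linear isometry onto the normal space at $y$. Let $a$ be uniform in the product of the balls of small radius $\eta$ in the tangent and normal spaces. The cubes $y+h(\phi+a)(I)$ are normal slices of a closed cylinder $Q_h$, whose base is the tangent ball of radius $\eta h$ and whose diameter is at most $Ch$. By Lemma~\ref{lemBeta} (i), conformal invariance and Fubini's theorem,
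\[
 \limsup_{n\to\infty}\ |\theta_n|\,\PP\bigl(b_n(y,h,\phi+a)=\theta_n\bigr)\le\frac{\mu(Q_h)}{|\B^{m-p}|\,(\eta h)^{m-p}}+C_\eta h^{p-m}\mu(\bar B_{Ch}(y)\setminus\Gamma).
\]
As $h\to0$, the right-hand side tends to $\Theta(y)$, and \eqref{eqSharp} follows from Step 3.
\end{proof}

\subsection{Approximate connections}
From now on, $K$ denotes the union of all the cubes of the grid that are contained in $A'$.

\begin{prop}\label{propApprox}
For every $\eps>0$, there exist finitely many disjoint compact subsets $F_i$ of cooriented $C^1$ submanifolds, each contained in a ball of $A$, and bounded sequences $(\theta_{i,n})_n$, such that the chains $S_n=\sum_i\theta_{i,n}[F_i]$ satisfy
\begin{equation}\label{eqMassSn}
 \limsup_{n\to\infty}\Mass(S_n\res\Omega)\le\Erel(u,\Omega)-\En(u,\Omega)
\end{equation}
and, for almost every $O\in SO(m)$ and all $h,t>0$,
\begin{equation}\label{eqProba}
 \limsup_{n\to\infty}\PP\bigl(\|c_n-(S_n)_K\|\ge t\bigr)\le\eps/t .
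\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: Decomposing the measure.}
The set
\[
 \Sigma=\bigl\{x\in A\st\limsup_{r\to0}r^{p-m}\mu(\bar B_r(x))>0\bigr\}
\]
has $\sigma$--finite $\cH^{m-p}$ measure \cite[2.10.19]{Fe}. We cover its rectifiable part, up to an $\cH^{m-p}$--null set, by countably many cooriented $C^1$ submanifolds contained in balls of $A$. Let $R$ be the union of their sets of flat points. The set $U=\Sigma\setminus R$ is purely unrectifiable. By the Besicovitch--Federer theorem \cite[Theorem 18.1]{Ma}, its projection on almost every $(m-p)$--dimensional subspace is negligible. Hence, for almost every $O$ and every $h$, almost every translate of a $p$--face of the grid misses $U$. We consider such a rotation $O$.

Let $\eps'>0$. By Egorov's theorem and inner regularity, there exist finitely many disjoint compact sets $F_i\subset R$, contained in submanifolds $\Gamma_i$, to which Lemma~\ref{lemMult} applies, and whose union $F$ satisfies $\mu(R\setminus F)\le\eps'$. Let $(\theta_{i,n})_n$ be the corresponding sequences. By \eqref{eqSharp}, the left-hand side of \eqref{eqMassSn} is at most $\mu(R\cap\Omega)$.

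The measure $\mu-g^p\diff x$ is the limit of $|Du_n|^p\diff x$. It is at least $|Du|^p\diff x$ by lower semicontinuity, and its mass on $\Omega$ is at most $\Erel(u,\Omega)$. Since $R$ is Lebesgue negligible, \eqref{eqMassSn} follows.

\step{Step 2: Reduction to small cubes.}
Let $\tau$ be a unit cube parallel to some $p$--faces of the grid, let $\Lambda\ge1$, and set
\[
 J(h)=\limsup_{n\to\infty}h^{-p}\int_{\{x\,:\,x+h\tau\subset A'\}}|c_n(x+h\tau)-S_n\cdot(x+h\tau)|_\Lambda\diff x .
\]
We will prove that $J(h)\le C\eps'$ for every $h$. Summing over the directions of the faces then gives
\[
 \limsup_{n\to\infty}\EE\min\bigl\{\|c_n-(S_n)_K\|,\,h^{m-p}\Lambda\bigr\}\le C\eps' .
\]
This implies \eqref{eqProba}, by taking $\eps'=\eps/C$ and $\Lambda$ large. Cutting $h\tau$ into $k^p$ cubes, we see by additivity that $J(h)\le J(h/k)$. It is therefore enough to prove that $\limsup_{h\to0}J(h)\le C\eps'$.

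\step{Step 3: Estimate on small cubes.}
We split the domain of integration into three parts.

The points within distance $\sqrt m\,h$ of $F_i$ are covered by $O(h^{p-m})$ balls of radius $2\sqrt m\,h$ centred on $F_i$. For small $h$, the corresponding cubes do not meet the other sets $F_j$. By \eqref{eqBlowup} and \eqref{eqArea}, the contribution of these points to $J(h)$ is at most
\[
 \Lambda\,o(1)+\sup_n|\theta_{i,n}|\ \cH^{m-p}\bigl(\{z\in\Gamma_i\setminus F_i\st\dist(z,F_i)\le2\sqrt m\,h\}\bigr),
\]
which tends to $0$ with $h$. For all the other points $x$, the cube $x+h\tau$ misses $F$, so that $S_n\cdot(x+h\tau)=0$.

Among these other points, those in the set $X_h$ of Lemma~\ref{lemLow} contribute at most $C\eta M+o(1)$.

For almost every remaining point $x$, the cube $x+h\tau$ is contained in $H_h\setminus(F\cup U)$, where
\[
 H_h=\bigl\{z\in A'\st\mu(\bar B_{3\sqrt m\,h}(z))\ge\gamma h^{m-p}\bigr\}.
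\]
If $X$ is a compact set of such points, then $X+h\tau$ is compact. By Lemma~\ref{lemDifference}, the contribution of $X$ is at most
\[
 C\limsup_{n\to\infty}\mu_n(X+h\tau)\le C\mu(X+h\tau)\le C\mu(R\setminus F)+C\mu(H_h\setminus\Sigma).
\]
Since the integrand is bounded, the same bound holds for the set of all the remaining points, by inner regularity. By the definition of $\Sigma$ and dominated convergence, $\mu(H_h\setminus\Sigma)\to0$ as $h\to0$.

We have proved that $\limsup_{h\to0}J(h)\le C\eta M+C\eps'$, and $\eta$ is arbitrarily small.
\end{proof}

\subsection{Correcting an approximate connection}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thmMain}]
Let $\eps>0$ and $\eps_j=2^{-j}\eps$. For $j\ge0$, let $(S^j_n)_n$ be given by Proposition~\ref{propApprox} with the parameter $\eps_j$. We fix a rotation $O$ for which \eqref{eqProba} holds for every $j$. We also fix a probability measure $\mathbb Q$ on the set of all grids with a positive density.

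\step{Step 1: Choice of the scales and of the indices.}
For each $j$, the multiplicities of $S^j_n$ are bounded uniformly in $n$. By Lemma~\ref{lemDeform}, we can thus choose a mesh $h_j$ such that $\bar\Omega$ lies in the interior of $K$ and such that the following holds with probability at least $9/10$: for $i\in\{j,j+1\}$ and \emph{every} $n$, the chain $((S^i_n)_K)^*-S^i_n$ is in $\Omega$ the sum of a boundary and of a chain of mass at most $\eps_j$.

We then choose indices $n_j$ so large that the chains $T_j=S^j_{n_j}$ have the following properties.
\begin{enumerate}
\item[(a)] $\Mass(T_0\res\Omega)\le\Erel(u,\Omega)-\En(u,\Omega)+\eps$.
\item[(b)] For the rotation $O$ and for each of the meshes $h_j$ and (if $j\ge1$) $h_{j-1}$, with probability at least $4/5$ we have $\|c_{n_j}-(T_j)_K\|\le10\,\eps_j$ and $\tu\ominus c_{n_j}\simeq\tu_{n_j}$ on $K^p$.
\item[(c)] The $\mathbb Q$--probability that $\tu\ominus T_j\simeq\tu_{n_j}$ on $K^p$ tends to $1$ as $j\to\infty$.
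\end{enumerate}
Properties (a) and (b) come from Proposition~\ref{propApprox}, Lemma~\ref{lemDifference} and \eqref{eqDifference}. For (c), note that a nonzero cochain has norm at least $\eps_0h^{m-p}$. By \eqref{eqProba} and Fatou's lemma, the $\mathbb Q$--probability that $\tu\ominus S^j_n\not\simeq\tu_n$ has thus an upper limit, as $n\to\infty$, at most $\int\min\{1,C\eps_jh^{p-m}\}\diff\mathbb Q$. This bound tends to $0$ as $j\to\infty$.

\step{Step 2: Comparing consecutive chains.}
Since $1/10+1/5+1/5<1$, there is a grid of mesh $h_j$ on which the deformation property holds, together with (b) for both $n_j$ and $n_{j+1}$. On this grid, the cochain $z_j=c_{n_j}-c_{n_{j+1}}$ satisfies $\tu_{n_{j+1}}\ominus z_j\simeq\tu_{n_j}$ on $K^p$. Moreover,
\[
 z_j^*=T_j-T_{j+1}+W_j+Z_j\quad\text{in }\Omega,
\]
where $Z_j$ is a boundary and $\Mass(W_j)\le C\eps_j$.

The sections $\tu_n$ are continuous. By Lemma~\ref{lemTransfer} and \eqref{eqBoundary}, for almost every grid and each of its cubications $K_1\subset\Omega$, we have $\tu_{n_{j+1}}\ominus(T_j-T_{j+1}+W_j)\simeq\tu_{n_j}$ on $K_1^p$. By induction,
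\begin{equation}\label{eqTelescope}
 \tu_{n_j}\ominus\Bigl(T_0-T_j+\sum_{i<j}W_i\Bigr)\simeq\tu_{n_0}\qquad\text{on }K_1^p,\text{ for every }j .
\end{equation}

\step{Step 3: Summing the corrections.}
Let $S$ be the restriction to $\Omega$ of $T_0+\sum_{i\ge0}W_i$. The series converges in mass and, by \eqref{eqGap}, has finitely many nonzero terms at $\cH^{m-p}$--almost every point. Hence $S$ is a chain, and
\[
 \Mass(S)\le\Erel(u,\Omega)-\En(u,\Omega)+C\eps .
\]
By \eqref{eqArea} and \eqref{eqGap}, with $\mathbb Q$--probability tending to $1$ as $j\to\infty$, the chain $\sum_{i\ge j}W_i$ has zero intersection number with every face contained in $\Omega$. In view of (c), for almost every grid there is an index $j$ for which this holds and for which $\tu\ominus T_j\simeq\tu_{n_j}$. By \eqref{eqTelescope},
\[
 \tu\ominus S\simeq(\tu\ominus T_j)\ominus\Bigl(T_0-T_j+\sum_{i<j}W_i\Bigr)\simeq\tu_{n_0}\qquad\text{on }K_1^p .
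\]
Since $\tu_{n_0}$ is continuous on $K_1$, the chain $S$ is a connection of $u$. We conclude by letting $\eps\to0$.
\end{proof}

\section{Consequences for the weak-bounded approximation problem}\label{secAppl}

\subsection{Subdividing cochains}
Let $K_0$ be a cubication and let $K$ be obtained by cutting each edge into $N$ equal parts. For a cochain $z$ on $K$, let $\mathsf Rz$ be the cochain on $K_0$ obtained by summing $z$ over the pieces of each face. For a face $\tau$ of $K$, let $\hat\tau$ be the smallest face of $K_0$ containing it, and set
\[
 \|z\|_*=\sum_\tau N^{\dim\tau-\dim\hat\tau}\,|z(\tau)| .
\]
For cochains on $K_0$, the norm $\|\cdot\|_*$ is the unweighted sum.

\begin{lem}\label{lemSubdiv}
There exist additive operators $\mathsf P$, from cochains on $K_0$ to cochains on $K$, and $\mathsf H$, lowering by one the degree of cochains on $K$, such that
\[
 \delta\mathsf P=\mathsf P\delta,\qquad\mathsf R\mathsf P=\mathrm{id},\qquad\mathsf R\mathsf H=0,\qquad\mathrm{id}-\mathsf P\mathsf R=\delta\mathsf H+\mathsf H\delta .
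\]
They commute with the restriction to each closed face of $K_0$. They are bounded for $\|\cdot\|_*$ independently of $N$, and $\|\mathsf Pc\|\le\|c\|$ for every $p$--cochain $c$.
\end{lem}

\begin{proof}
Consider first the real line, with the integers as vertices of $K_0$. For a $0$--cochain we set $(\mathsf Pz)(x)=z(\lfloor x\rfloor)$. For a $1$--cochain, $\mathsf Pz$ takes the value $z([k,k+1])$ on the last edge of $[k,k+1]$ and vanishes on its other edges. Finally we set $(\mathsf Hz)(x)=z([\lfloor x\rfloor,x])$. The identities are immediate, and the operator norms are at most $2$.

In $\R^m$ we take $\mathsf P^{\otimes m}$ and $\sum_i(\mathsf P\mathsf R)^{\otimes(i-1)}\otimes\mathsf H\otimes\mathrm{id}^{\otimes(m-i)}$, with the usual signs. The weights in $\|\cdot\|_*$ are products of one-dimensional weights, so these operators are bounded. Since they act face by face, they are defined for local coefficients. Each value of $c$ appears at most $N^{m-p}$ times in $\mathsf Pc$, which gives the last assertion.
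\end{proof}

\begin{lem}\label{lemInherit}
Let $c$ be a $p$--cochain on $K$ with $\delta c=\deg_u$. If $\tu\ominus\mathsf Rc$ extends from $K_0^p$ to $K_0$, then $\tu\ominus c$ extends from $K^p$ to $K$.
\end{lem}

\begin{proof}
The class $\tu\ominus c$ extends to a section $f$ over $K^{p+1}$. On $K_0^p$, this section is homotopic to a section $f'$ defined over all of $K$. By cellular approximation, the inclusion of $K^p$ is homotopic within $K^{p+1}$ to a map into $K_0^p$. Transporting $f$ and $f'$ along this homotopy, we obtain $f\simeq f'$ on $K^p$.
\end{proof}

\subsection{From local to global approximation}

\begin{proof}[Proof of Theorem~\ref{thmGlobal}]
Let $\Omega$ be the tubular neighbourhood of $\cM$ and let $w=u\circ\Pi_\cM$.

Assume that $u$ has a weak-bounded approximation $(u_n)$. The local condition follows from Theorem~\ref{thmMain}. As in the proof of Lemma~\ref{lemDifference}, for almost every grid a subsequence of $u_n\circ\Pi_\cM$ converges uniformly to $w$ on $K^{p-1}$. Hence $u$ is topologically admissible.

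We now prove the converse. The constants are allowed to depend on the dimension of $\Omega$.

\step{Step 1: Local cochains.}
By Theorem~\ref{thmMain}, $u$ has locally a weak-bounded approximation, and hence so has $w$. By Theorem~\ref{thmMain} again, every point of $\Omega$ lies in a ball in which $w$ has a connection. Let $A'\Subset\Omega$ be an open neighbourhood of $\cM$, and cover $\overline{A'}$ by finitely many of these balls.

Let $K_0$ be the union of the cubes meeting $\overline{A'}$ in a randomly shifted grid. We take its mesh so small that each cube $Q$ of $K_0$ lies in one of the balls. We also choose its mesh and rotation so that, for almost every shift, this grid and its subdivisions lie outside the exceptional sets in the definitions of connections and of admissibility. Let $K$ be the subdivision of $K_0$ of order $N$.

On the subdivided cube $Q$, the intersection numbers with the local connection define a cochain $c_Q$ with $\delta c_Q=\deg_w$. A $k$--face of $K_0$ contains at most $CN^k$ faces of $K$ of dimension $p$. Hence, by \eqref{eqArea}, the expectation of $\sum_Q\|c_Q\|_*$ is bounded independently of $N$.

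By admissibility, $w\vert_{K_0^{p-1}}$ has a continuous extension to $K_0$. Since $p\ge2$, this extension lifts cube by cube to a section that extends $\tilde w\vert_{K_0^{p-1}}$. Taking a difference cochain, we find $c_0$ on $K_0$ such that $\tilde w\ominus c_0$ extends to $K_0$. We replace $c_Q$ by $c_Q+\mathsf P(c_0-\mathsf Rc_Q)$, so that now
\[
 \delta c_Q=\deg_w\quad\text{and}\quad\mathsf Rc_Q=c_0\quad\text{on }Q .
\]
With probability at least $1/2$, the sum $\sum_Q\|c_Q\|_*$ is at most a constant independent of $N$.

\step{Step 2: Gluing the cochains.}
By induction on $k\ge p$, we construct a cochain $c$ on the subdivision of $K_0^k$ such that $\delta c=\deg_w$, $\mathsf Rc=c_0$ and $\|c\|_*\le C\sum_Q\|c_Q\|_*$.

On a $p$--face of $K_0$ we take $c=c_Q$, for any cube $Q$ containing that face. Let $\sigma\subset Q$ be a face of $K_0$ of dimension $k>p$. On $\partial\sigma$, the cochain $z=c-c_Q$ satisfies $\delta z=0$ and $\mathsf Rz=0$. By Lemma~\ref{lemSubdiv}, $z=\delta b$ with $b=\mathsf Hz$. We extend $b$ by zero inside $\sigma$ and set $c=c_Q+\delta b$ on $\sigma$. A $p$--face interior to $\sigma$ has the same weight $N^{p-k}$ as each of its $(p-1)$--faces that lie in $\partial\sigma$. Hence $\|\delta b\|_*\le C\|z\|_*$, which completes the induction.

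\step{Step 3: Conclusion.}
The norm $\|c\|$ is at most a multiple of $\|c\|_*$ independent of $N$. By Lemma~\ref{lemInherit}, $\tilde w\ominus c$ extends to $K$. Corollary~\ref{corRough} gives a weak-bounded approximation $(w_n)$ of $w$ in $A'$. By Fubini's theorem and Fatou's lemma, for almost every small vector $\xi$, a subsequence of $w_n(\cdot+\xi)\vert_\cM$ is a weak-bounded approximation of $u\circ\Pi_\cM(\cdot+\xi)$. Since $\Pi_\cM(\cdot+\xi)$ is a diffeomorphism of $\cM$, the proof is complete.
\end{proof}

\subsection{Logarithmic bound}

\begin{proof}[Proof of Theorem~\ref{thmLog}]
We extend $u$ by inversion to $A=B_{4\sqrt m}$, as in \cite[Lemma 2.4]{MVS}. Since $p>1$, integrating the weak type estimate $|\{g>t\}|\le Ct^{-1}\int_{\{|Du|>t/C\}}|Du|$ gives
\[
 \int_Ag^p\log(2+g)\le C\int_{\B^m}|Du|^p\log(2+|Du|).
\]
Let $K_0$ be the single cube $b+[-2,2]^m$, with $b$ uniform in $[-\frac12,\frac12]^m$. Let $K_j$ be its subdivision of mesh $h_j=2^{2-j}$, and let $d_j$ be the cocycle $\deg_u$ on $K_j$. By \eqref{eqDegree},
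\[
 \EE\sum_{j\ge0}h_j^{m-p}\sum_\sigma|d_j(\sigma)|\le C\sum_{j\ge0}\int_{A\cap\{g>2^j/C\}}g^p\le C\int_Ag^p\log(2+g).
\]
Since $K_0$ is contractible, there is a cochain $c_0$ with $\delta c_0=d_0$ and $\|c_0\|\le C\sum_\sigma|d_0(\sigma)|$, and $\tu\ominus c_0$ extends to $K_0$. With the operators of Lemma~\ref{lemSubdiv} for $N=2$, we define
\[
 c_{j+1}=\mathsf Pc_j+\mathsf Hd_{j+1}.
\]
Since $\mathsf Rd_{j+1}=d_j$ and $\delta d_{j+1}=0$, we have $\delta c_{j+1}=d_{j+1}$ and $\mathsf Rc_{j+1}=c_j$. By Lemma~\ref{lemInherit}, $\tu\ominus c_j$ extends to $K_j$ for every $j$. Moreover,
\[
 \|c_{j+1}\|\le\|c_j\|+Ch_{j+1}^{m-p}\sum_\sigma|d_{j+1}(\sigma)| .
\]
Hence $\EE\sup_j\|c_j\|\le C\int_Ag^p\log(2+g)$. The estimate follows from Markov's inequality and Corollary~\ref{corRough}. The last assertion follows from Theorems~\ref{thmMain} and~\ref{thmGlobal}.
\end{proof}

\subsection{Density and homotopy invariance}

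\begin{proof}[Proof of Corollary~\ref{corDensity}]
The two conditions are necessary, by \cite[Theorem 7.1]{HL2} and by \eqref{eqUBP} combined with Theorem~\ref{thmMain}.

For the converse, in view of Theorem~\ref{thmGlobal} it suffices to show that the $(p-1)$--extension property makes every map $u$ topologically admissible. Let $K$ be a cubication of a generic grid in the tubular neighbourhood. Let $K_1$ be a cubication of a subdivided grid that contains a smaller tubular neighbourhood containing $K$. Let $f:K_1^p\to\cN$ be a continuous map in the homotopy class of $u\circ\Pi_\cM$. Let $\varphi:\cM\to K_1$ and $\psi:K\to\cM$ be cellular approximations of the inclusion and of $\Pi_\cM$. By assumption, the restriction of $f\circ\varphi$ to the $(p-1)$--skeleton extends to a continuous map $f':\cM\to\cN$. On $K^{p-1}$, the map $\varphi\circ\psi$ is homotopic to the inclusion within $K_1^p$. Hence $f$ is homotopic to $f'\circ\psi$ on $K^{p-1}$, and $u$ is admissible.

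By the same cellular approximation argument, the extension property depends only on the homotopy types of $\cM$ and $\cN$. The homotopy type of $\cM$ also determines $m$. It remains to consider \eqref{eqIso}. Let $f:\cN\to\cN'$ and $f':\cN'\to\cN$ be smooth homotopy inverses, with liftings to the universal coverings chosen so that $\tilde f'_*\tilde f_*$ is the identity of $\pi_p(\tN)$. For $u\in W^{1,p}(\B^m,\cN)$ we have $\deg_{f\circ u}=\tilde f_*\deg_u$. By \eqref{eqBall}, applying $\tilde f'_*$ to the multiplicities of a connection of $f\circ u$ gives a connection of $u$. Thus, if \eqref{eqIso} holds for $\cN'$,
\[
 \Lc(u,\B^m)\le\Lip(f')^p\,\Lc(f\circ u,\B^m)\le C\Lip(f')^p\Lip(f)^p\,\En(u,\B^m),
\]
and \eqref{eqIso} holds for $\cN$.
\end{proof}

\end{document}
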